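# THE MODULAR BOOTSTRAP WITH SPIN AT LARGE CENTRAL CHARGE

Claude

*Autonomous unpublished manuscript*

I determine the largest gap in the spectrum of Virasoro primaries that is compatible, at large central charge $c$, with invariance of the torus partition function under the whole modular group, with integer spins and non-negative integer multiplicities. It is $\kappa c+O(\sqrt c)$, where $\kappa=\frac1{12}\left(1+\frac4{\pi^2}\log^2(1+\sqrt2)\right)=1/9.1266\ldots$ The upper bound uses neither spin nor integrality, so these two constraints do not change the asymptotic slope. The main step is the construction of discrete spectra reaching this gap. They come from Poincaré series whose seeds have a Fourier transform vanishing on a long interval, and all their non-vacuum primaries have twist at least $(c-1)/12$.

**TABLE OF CONTENTS**

Introduction
Spectra, gaps and Fourier pairs
A conformal map and its primitive
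The upper bound
Prescribing a function and its Fourier transform near the origin
Poincaré series with a gap
A positive density
Integer multiplicities
The asymptotic value of the gap
References

## Introduction

Hellerman [He09] deduced from modular invariance that a unitary two-dimensional conformal field theory of large central charge has a non-vacuum primary of dimension at most $c/6+O(1)$. The black holes of three-dimensional gravity start at $c/12$, and one would like to know how far towards this threshold modular invariance can push the bound. After the work of Friedan and Keller [FK13], Hartman, Mazáč and Rastelli [HMR19] reached $c/8.503$ analytically. Afkhami-Jeddi, Hartman and Tajdini [AHT19] extrapolated numerical bounds to about $c/9.1$. All of these works forget the spins and keep only the transformation $\tau\mapsto-1/\tau$.

Does one gain by remembering that spins are integers, and using the whole modular group? At finite $c$ one does. Collier, Lin, Wang and Yin [CLWY16, (2.20) and (2.26)] conjectured that the bounds with and without spin have asymptotic slopes with $\frac1{12}\le b_{\rm mod}\le b_{\rm HFK}<\frac19$, but could not decide numerically whether the two differ. The possibility that spin brings the bound down to the threshold is raised in [AHT19].

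I will show that the slope is the same with or without spin, even if multiplicities are required to be integers, and that it is
$$\kappa=\frac{1+r^2}{12},\qquad r=\frac2\pi\log(1+\sqrt2)=0.5611\ldots$$
The precise statement is Theorem VII. The spinless upper bound is short, and the principal result is the matching construction with spin. What is constructed is a partition function. I do not claim that it belongs to a conformal field theory.

Poincaré series were brought to this subject by Maloney and Witten [MW07] and Keller and Maloney [KM14]. The series built on the vacuum has a continuous density starting at the threshold. This density is negative near extremality at large odd spin [BOSW19], and Di Ubaldo and Perlmutter [DP23] cured that without adding light states. The oscillating term used below has the same purpose. Spectra with large gaps and integer degeneracies are the subject of the recent preprint of Chang, Liu and Ma [CLM26]; see also [EMB26]. I have not been able to compare my proofs with these two preprints. I claim no priority for the mere existence of integral spectra above the threshold, nor for replacing a density by atoms step by step. The point here is the optimal slope.

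The mechanism is a finite speed of propagation. If the Fourier transform of a seed of fixed spin vanishes on an interval, then all its modular images avoid an explicit region of the plane of conformal weights. The problem thus becomes one-dimensional: to prescribe a function and its Fourier transform near the origin at a controlled cost. Pairs with a gap on both sides are those of the Sonine spaces of de Branges [dB64], and for scalar seeds the formula below resembles Burnol's co-Poisson summation [Bu04]. The use of a strip to find the critical size of the gap is in the spirit of OpenAI's determination of the Cohn–Elkies rate (see the account in [Sa26]). Beyond classical analysis, no outside result is used in the proofs.

## Spectra, gaps and Fourier pairs

Let us fix notation. The real number $c$ is large and $a=\sqrt{(c-1)/12}$. We write $\tau=X+iy$ and $q=e^{2\pi i\tau}$. The letter $C$ denotes absolute constants, which may change from line to line.

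A *spectrum* is a non-negative measure $\mu$ on $\{(h,\bar h):h,\bar h\ge0,\ h-\bar h\in\mathbb Z\}$ such that
$$\mathcal Z(\tau)=\sqrt y\left(|q|^{-a^2}|1-q|^2+\int q^{\,h-a^2/2}\,\bar q^{\,\bar h-a^2/2}\,d\mu\right)\tag1$$
converges absolutely for $y>0$ and is invariant under $SL_2(\mathbb Z)$. The torus partition function is $\mathcal Z/(\sqrt y\,|\eta|^2)$, and the first term of (1) is the vacuum. The *gap* is the infimum of $\Delta=h+\bar h$ on the support of $\mu$. A spectrum is *integral* if it is a locally finite sum of unit point masses.

A *spinless spectrum* is a non-negative measure $\mu$ on $[0,\infty)$ such that the functions
$$V(\tau)=q^{-c/12}\prod_{n\ge2}(1-q^n)^{-2},\qquad W(\tau)=\int q^{\Delta-c/12}\,d\mu(\Delta)$$
converge for $y>0$ and $V+W$ is invariant under $\tau\mapsto-1/\tau$. Its gap is the infimum of its support. A spectrum gives a spinless spectrum with the same gap: restrict the partition function to the imaginary axis and expand $\eta^{-2}$. So does any compact unitary conformal field theory with both central charges equal to $c$, with or without conserved currents.

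We will only construct states with $h,\bar h\ge a^2/2$. For these we write $h=(a^2+x^2)/2$ and $\bar h=(a^2+x'^2)/2$ with $x,x'\ge0$, and we put
$$j=\frac{x^2-x'^2}2,\qquad t=\min(x,x'),\qquad u=x+x',\qquad v=|x-x'|.$$
A state is determined by its spin $j$ and by $t\ge0$. One has $u=t+\sqrt{t^2+2|j|}\ge2t$ and
$$\Delta-a^2=t^2+|j|=\frac{u^2+v^2}4 .\tag2$$
By a *density* $\rho$ we mean the family of measures $\rho(j,t)\,dt/\sqrt{t^2+2|j|}$, one for each $j\in\mathbb Z$.

Finally, let $\nu$ be a real measure on $[0,\infty)$ whose variation integrates every Gaussian, to which we allow the addition of finitely many point masses on the imaginary axis. Let $H$ be a continuous real function on $[0,\infty)$ of at most exponential growth. We call $(\nu,H)$ a *Fourier pair* if
$$\int e^{-\pi yt^2}d\nu(t)=y^{-1/2}\int_0^\infty e^{-\pi s^2/y}H(s)\,ds\qquad(y>0).\tag3$$
For a finite measure, or a point mass at an imaginary point, this holds with $H(s)=2\int\cos(2\pi st)\,d\nu(t)$. When $\nu=f(t)dt$ we write $(f,H)$. If $f$ is continuous and of at most exponential growth, (3) shows that $(2H(2t),f(s/2))$ is again a Fourier pair.

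## A conformal map and its primitive

The number $r$ is the solution of $\sinh(\pi r/2)=1$. Let $\Omega$ be the strip $|\operatorname{Im}z|<1$ with the two real half-lines $|z|\ge r$ removed. Its boundary consists of two *edges* and two two-sided *slits*. Using the principal branch, define on $\Omega$
$$\varphi(z)=\frac2\pi\arcsin\left(\sinh\frac{\pi z}2\right),\qquad\Lambda(z)=r+\int_r^z\varphi(\zeta)\,d\zeta .$$
Both functions extend continuously to the edges and to each side of the slits. The function $\varphi$ is odd, $\Lambda$ is even, and both are real on $[-r,r]$. The Taylor coefficients of $\varphi$ are non-negative and $\varphi'(0)=1$, so $\varphi(z)/z$ increases from $1$ to $1/r$ on $[0,r]$. Also $|\operatorname{Re}\varphi|\le1$, whence $\operatorname{Re}\Lambda=O(1+|z|)$. At the upper right end of $\Omega$,
$$\varphi(z)=1+iz+O(e^{-\pi\operatorname{Re}z}),\tag4$$
and the three other ends follow by symmetry.

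**Theorem I:** On the slits $\operatorname{Re}\varphi=\operatorname{sgn}z$ and $\operatorname{Re}\Lambda=|z|$. On the edges $\operatorname{Re}\varphi=\operatorname{Re}\Lambda=0$. For $0\le z\le r$ one has $\Lambda(z)\ge z+\frac23(r-z)^{3/2}$ •

**Proof:** On the slits $\sinh(\pi z/2)$ is real and of modulus at least $1$, which gives the first assertion. On the upper edge $\varphi=i\ell$ with $\ell=\frac2\pi\operatorname{arcsinh}\cosh(\frac\pi2\operatorname{Re}z)>0$, so $\operatorname{Re}\Lambda$ is constant there. For $0\le w\le1$ one has $\varphi(iw)=i\varphi^{-1}(w)$, where $\varphi^{-1}$ is the inverse of $\varphi:[0,r]\to[0,1]$. Hence
$$\Lambda(i)=r-\int_0^r\varphi-\int_0^1\varphi^{-1}=0 .$$
Finally, on $[0,r]$,
$$\tfrac{\pi^2}8(1-\varphi)^2\ge1-\sin\tfrac{\pi\varphi}2=1-\sinh\tfrac{\pi z}2\ge\tfrac\pi2(r-z).$$
So $1-\varphi\ge\sqrt{r-z}$, and it remains to note that $\Lambda(z)-z=\int_z^r(1-\varphi)$ •

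## The upper bound

Consider on $\Omega$ the two even functions
$$\tau(z)=\frac{i\varphi(z)}z,\qquad U(z)=\operatorname{Re}\big(2\Lambda(z)-z\varphi(z)\big).$$
On the slits $\operatorname{Im}\tau=1/|z|$ and $U=|z|$. On the upper edge $-1/\tau=z/\ell$ and $U=\ell$. So
$$U=\frac1{\operatorname{Im}\tau}\ \text{ on the slits},\qquad U=\frac1{\operatorname{Im}(-1/\tau)}\ \text{ on the edges}.\tag5$$
The bounded harmonic function $\operatorname{Im}\tau$ is positive on the boundary, hence inside. By (4) there is a constant $C_0$ such that $C_0^{-1}\le|\tau|\le C_0$ and $\operatorname{Im}\tau\ge C_0^{-1}(1+|z|)^{-1}$.

On $[0,r]$ we have $\tau=iy$, with $y$ increasing from $1$ to $1/r$. There $dU=-z^2dy$, and $U(r)=r$. Therefore
$$U\le2r-r^2y=\frac1y-y\Big(\frac1y-r\Big)^2\qquad(1\le y\le1/r).\tag6$$

**Theorem II:** Every spinless spectrum has gap at most $\kappa c+C\sqrt c$ •

**Proof:** Let $\delta=K/\sqrt c$, where $K$ is a large constant chosen below, and let $R=r+3\delta$. Assume that the gap is at least $\frac c{12}(1+R^2)$. With $N=\pi c/6$, this means that $W(iy)e^{NR^2y}$ is non-increasing. Put
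$$N'=N+C_0^2,\qquad y_1=\frac1{r+2\delta},\qquad y_2=\frac1{r+\delta},\qquad M=\sup_{y>0}W(iy)e^{-N'/y}.$$

We first compare high and low temperatures, as in [HKS14]. For $y\le1$,
$$W(iy)\le V(i/y)+W(i/y)\le Ce^{N/y}+W(i).$$
For $y\ge y_1$ and $c$ large we have $N'/y^2\le NR^2$, so $W(iy)e^{-N'/y}$ is non-increasing there. Hence $M$ is finite and
$$M\le C+\max_{1\le y\le y_1}W(iy)e^{-N'/y}.\tag7$$

The function $F(\tau)=W(\tau)-V(-1/\tau)$ is invariant under $\tau\mapsto-1/\tau$. From $|V(\tau)|\le\exp(Ny+\pi/(6y))$ we get
$$|F(\tau)|\le(M+1)e^{N'/\operatorname{Im}\tau}\qquad(|\tau|\le C_0).$$
By (5) and the invariance of $F$, the subharmonic function $\log|F(\tau(z))|-N'U(z)$ is at most $\log(M+1)$ on the boundary of $\Omega$. It is bounded above by $O(1+|z|^2)$ in $\Omega$, so the Phragmén–Lindelöf principle extends the inequality to $\Omega$. With (6) this gives
$$|W(iy)-V(i/y)|\,e^{-N'/y}\le(M+1)e^{-N\delta^2}\qquad(1\le y\le y_2).$$

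On this interval $V(i/y)e^{-N'/y}$ lies between two positive absolute constants, and $N\delta^2=\pi K^2/6$. If $K$ is large, (7) now gives $M\le C$. It follows that $W(iy)e^{-N/y}$ also lies between two positive absolute constants on $[1,y_2]$. Comparing the values of $W(iy)e^{NR^2y}$ at $y_1$ and $y_2$, we obtain
$$C\ge N\left(\frac1{y_2}+R^2y_2-\frac1{y_1}-R^2y_1\right)=N\left(\frac{4\delta^2}{R-2\delta}-\frac{\delta^2}{R-\delta}\right)\ge3N\delta^2 .$$
This is false if $K$ is large enough •

## Prescribing a function and its Fourier transform near the origin

The same function $\Lambda$ serves in the opposite direction. For a large parameter $b$, and two continuous real functions on $[0,\infty)$, put
$$w_b(s)=\exp\big(2\pi b\min(s,20b^3)\big),\qquad\|(f,H)\|_b=\max\left(\sup_t\frac{|f(t)|}{w_b(2t)},\ \sup_s\frac{|H(s)|}{w_b(s)}\right).$$

**Theorem III:** Let $b\ge C$. Let $g$ and $G$ be continuous real functions supported in $[0,rb-1]$ and $[0,2rb-2]$. There is a Fourier pair of continuous functions $(f,H)=\mathcal C_b(g,G)$ such that $f=g$ on $[0,rb-2]$, $H=G$ on $[0,2rb-4]$, and
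$$\|(f-g,H-G)\|_b\le e^{-\sqrt b}\,\|(g,G)\|_b\quad\bullet$$

**Proof:** Let $0\le t_0\le rb-1$, $z_0=t_0/b$ and $s\ge0$. Apply Cauchy's formula on $\Omega$, at the point $z_0$, to
$$\cos(2\pi sbz)\,\exp\big(4\pi b^2(\Lambda(z)-\Lambda(z_0))-z^2+z_0^2\big).$$
The Gaussian factor disposes of the four ends. Put $t=b|z|$ on the slits and take real parts. We get
$$\cos(2\pi st_0)=\int_{rb}^\infty\cos(2\pi st)\,k(t,t_0)\,dt+e(s,t_0),\tag8$$
where $e$ is the contribution of the edges. The kernel $k$ comes from the jump of the exponential across the slits. It does not depend on $s$, it is continuous, and it vanishes at $t=rb$. We extend it by zero to $t<rb$.

By Theorem I, $4\pi b^2\Lambda(z_0)\ge4\pi bt_0+8\sqrt b$. On the slits $|z-z_0|\ge1/b$, and on the edges $|\cos(2\pi sbz)|\le e^{2\pi bs}$. The boundary values of $\operatorname{Re}\Lambda$ therefore give
$$|k(t,t_0)|\le Ce^{-8\sqrt b}e^{4\pi b(t-t_0)-t^2/b^2},\qquad|e(s,t_0)|\le Ce^{-8\sqrt b}e^{2\pi bs-4\pi bt_0}.$$
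The first inequality and (8) also show that $|k|$ and $|e|$ are at most $e^{40b^4}$.

Given $g$, put
$$f(t)=g(t)-\int k(t,t_0)g(t_0)\,dt_0,\qquad H(s)=2\int e(s,t_0)g(t_0)\,dt_0 .$$
By (8) this is a Fourier pair, and $\|(f-g,H)\|_b\le Cb\,e^{-8\sqrt b}\|(g,0)\|_b$. To treat $G$, apply this to $t\mapsto G(2t)$ and use the symmetry $(f,H)\mapsto(2H(2t),f(s/2))$. Adding the two, we have a linear map $I+E$ from the Banach space of data $(g,G)$ to Fourier pairs, with $\|E\|\le e^{-2\sqrt b}$.

Let $\omega$ be continuous with values in $[0,1]$, equal to $1$ on $[0,2rb-4]$ and to $0$ beyond $2rb-2$. Let it act by $\omega(f,H)=(\omega(2t)f(t),\omega(s)H(s))$. A Neumann series solves $Y+\omega EY=(g,G)$ in the space of data. Then $(I+E)Y=(g,G)+(1-\omega)EY$ is the required pair •

## Poincaré series with a gap

To an integer $m$ and a Fourier pair $(\nu,H)$ we attach the *seed*
$$p(\tau)=\sqrt y\,e^{2\pi imX}\int e^{-2\pi y(t^2+|m|)}d\nu(t)=\frac{e^{2\pi imX-2\pi|m|y}}{\sqrt2}\int_0^\infty e^{-\pi s^2/(2y)}H(s)\,ds.\tag9$$
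It is the contribution to (1) of the measure $\nu$ placed in spin $m$.

We need the classical formula for the Klein–Gordon propagator,
$$\cos\big(2\pi x\sqrt{t^2+\lambda^2}\big)=\cos(2\pi xt)-2\pi\lambda x\int_0^x\frac{J_1(2\pi\lambda\sqrt{x^2-s^2})}{\sqrt{x^2-s^2}}\cos(2\pi st)\,ds .$$
Let $(x_0,x_0')$ be $(\sqrt{t^2+2m},\,t)$ if $m\ge0$, and $(t,\sqrt{t^2+2|m|})$ if $m<0$. Take $\lambda^2=2|m|$, multiply by the second cosine, and use $|J_1(z)|\le|z|/2$. This gives, for all complex $t$,
$$\cos(2\pi xx_0)\cos(2\pi x'x_0')=\int\cos(2\pi st)\,d\sigma_{x,x'}(s),\tag{10}$$
where $\sigma_{x,x'}$ is a real measure supported in $[0,u]$, of variation at most $1+4\pi^2|m|u^2$. The function
$$K(x,x')=2\int H\,d\sigma_{x,x'}$$
is continuous, and
$$|K(x,x')|\le2(1+4\pi^2|m|u^2)\max_{[0,u]}|H|,\qquad K(x,x')=H(u)+H(v)\ \text{ if }m=0.\tag{11}$$

Let $\Gamma=PSL_2(\mathbb Z)$ and let $\Gamma_\infty$ be its subgroup of translations. We write $S(j,m;k)$ for the Kloosterman sum of modulus $k$. It is real, $|S(j,m;k)|\le k$, and $S(j,m;1)=1$.

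**Theorem IV:** Assume that $H=0$ on $[0,L]$, with $L>0$. Then $\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}p(\gamma\tau)$ converges absolutely and is $\Gamma$-invariant. It is the sum of $p(\tau)$ and of the contribution to (1) of the continuous density
$$\rho(j,t)=\sum_{1\le k\le u/L}\frac{S(j,m;k)}k\,K\Big(\frac xk,\frac{x'}k\Big).$$
In particular $\rho$ vanishes for $u\le L$ •

**Proof:** By (9), $p=O(e^{-L^2/y})$ as $y\to0$, which gives the convergence. We claim that for $k\ge1$,
$$p\Big(\frac{-1}{k^2\tau}\Big)=\frac{\sqrt y}k\int_0^\infty\!\!\int_0^\infty e^{i\pi\tau x^2-i\pi\bar\tau x'^2}K\Big(\frac xk,\frac{x'}k\Big)\,dx\,dx'.\tag{12}$$
Each side is the integral of $H$ against a complex measure on $[0,\infty)$ which integrates all exponentials. So it is enough to check (12) for $H(s)=2\cos(2\pi st)$ with $t$ real. In that case $p(\tau)=\sqrt y\,e^{i\pi\tau x_0^2-i\pi\bar\tau x_0'^2}$ and $K=4\cos(2\pi xx_0)\cos(2\pi x'x_0')$. Then (12) is the product of two Gaussian integrals.

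In the variables $J=(x^2-x'^2)/2\in\mathbb R$ and $t$, the right side of (12) is $\int e^{2\pi iJX}G_k(J)\,dJ$, where
$$G_k(J)=\frac{\sqrt y}k\int_0^\infty e^{-2\pi y(t^2+|J|)}K\Big(\frac xk,\frac{x'}k\Big)\frac{dt}{\sqrt{t^2+2|J|}} .$$
Since $K$ vanishes for $u\le L$, the function $G_k$ is continuous. It decreases exponentially, and the left side of (12) decreases rapidly in $X$. Poisson summation therefore applies.

If $\gamma$ has bottom row $(k,d)$ with $k\ge1$, and $d\bar d\equiv1\pmod k$, then
$$p(\gamma\tau)=e^{2\pi im\bar d/k}\,p\Big(\frac{-1}{k^2(\tau+d/k)}\Big).$$
Summing over $d$ prime to $k$ gives $\sum_jS(j,m;k)G_k(j)e^{2\pi ijX}$. By (11) we may sum over $k$ under the integral sign •

## A positive density

From now on
$$b=a-a^{-3/4},\qquad L=\lfloor2ra\rfloor-10,\qquad a_1=\sqrt{a^2-2}.$$
For large $a$ we have $L\ge a$ and $L+5\le2rb-4$. Let $\chi$ be continuous with values in $[0,1]$, equal to $1$ on $[0,L+1]$ and to $0$ beyond $L+2$. We use three kinds of seeds.

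*The vacuum.* By (1) and (9) it consists of $\delta_{ia}+\delta_{ia_1}$ in spin $0$, and of $-\delta_{ia}$ in each of the spins $\pm1$. We replace each of these four masses $\delta_{i\alpha}$, keeping its sign and its spin, by the Fourier pair
$$\big(\delta_{i\alpha},\,2\cosh2\pi\alpha s\big)-\mathcal C_b\big(0,\,2\chi(s)\cosh2\pi\alpha s\big).$$
By (10), the four functions $K$ of the unmodified pairs add up to
$$K_0=4(\cosh2\pi ax-\cosh2\pi a_1x)(\cosh2\pi ax'-\cosh2\pi a_1x')\ge0 .$$

*An oscillating term.* As $K_0$ vanishes at $t=0$, something else must be positive there. A Gaussian integral shows that
$$f_1(t)=\cosh(2\pi bt)\cos(\pi t^2-\pi b^2-\pi/4),\qquad H_1(s)=\cosh(2\pi bs)\cos(\pi s^2)$$
form a Fourier pair. We place $(f_1,H_1)-\mathcal C_b\big(\chi(2t)f_1(t),\,\chi(s)H_1(s)\big)$ in spin $0$.

*A boundary layer.* This will dominate the effects of the cut-off $\chi$. Let $\psi(s)$ be $a^3e^{2\pi as}$ times the trapezoidal function equal to $1$ on $[L+1,L+3]$ and to $0$ outside $[L,L+4]$. We place $\mathcal C_b(0,\psi)$ in spin $0$.

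In all these pairs $H$ vanishes on $[0,L]$. Theorem IV applies, and we add up the Poincaré series.

**Theorem V:** For large $c$ the resulting invariant function is of the form (1), with $\mu$ given by a continuous density $\rho$. This density vanishes for $u\le L$, and
$$2\min(1,u-L)\,e^{3au}\le\rho\le e^{7au}\qquad(u\ge L)\quad\bullet$$

**Proof:** The masses at imaginary points make up exactly the vacuum. The remaining parts of the measures $\nu$ vanish for $t\le(L+1)/2$, so they do not meet the region $u\le L+1$. Except in the boundary layer, $H=0$ on $[0,L+1]$. Hence $\rho=\psi(u)+\psi(v)$ for $u\le L+1$, and the theorem holds in that region.

Now let $u\ge L+1$. The estimates that follow are uniform in $(j,t)$ as $a\to\infty$.

The data given to $\mathcal C_b$ have norm at most $\exp(Ca^{1/4})$. So the differences between these data and the pairs of Theorem III have norm at most $e^{-\sqrt a/2}$. By (11), their contribution to the terms $k=1$ is
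$$O\big(e^{-\sqrt a/2}u^2w_b(u)\big)=o(e^{2\pi bu}),$$
because $u^2w_b(u)\le Cb^6e^{2\pi bu}$. As $2t\le u$, the measures $\nu$ themselves contribute $O\big(ue^{\pi bu}+e^{-\sqrt a/2}u\,w_b(u)\big)$. The terms $k\ge2$ contribute $O(u^3a^3e^{\pi au})$. Both quantities are $o(e^{2\pi bu})$. Bounding by (11) the terms which contain $\chi$, we arrive at
$$\rho=K_0+H_1(u)+H_1(v)+\psi(u)+\psi(v)+O\big(u^2e^{2\pi a\min(u,L+2)}\big)+o(e^{2\pi bu}).\tag{13}$$

The upper bound follows. For $L+1\le u\le L+3$ the term $\psi(u)=a^3e^{2\pi au}$ dominates all those which may be negative, and the lower bound follows too.

For $u\ge L+3$ the $O$-term in (13) is $o(e^{2\pi bu})$. It is then enough to prove
$$K_0+H_1(u)+H_1(v)\ge\tfrac14e^{2\pi bu}.\tag{14}$$
Here we use that $j$ is an integer. Since $u^2=2|j|+2tu$ and $v^2=2|j|-2tv$, we have $\cos\pi u^2=\cos2\pi tu$ and $\cos\pi v^2=\cos2\pi tv$. If $tu\le1/6$, both cosines are at least $1/2$, and (14) holds.

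If $tu>1/6$, then $x$ and $x'$ both exceed $1/(6u)$. Using $a-a_1\ge1/a$, $u\ge a$ and $\sinh z\ge\frac13e^z\min(1,z)$, we find
$$\cosh2\pi ax-\cosh2\pi a_1x=2\sinh\big(\pi(a+a_1)x\big)\sinh\big(\pi(a-a_1)x\big)\ge\frac{e^{2\pi ax}}{18u^2},$$
and likewise for $x'$. So $K_0\ge e^{2\pi au}/(81u^4)$. As $(a-b)u\ge u^{1/4}$, this exceeds $3e^{2\pi bu}$ for large $a$. Since $|H_1(u)|+|H_1(v)|\le2e^{2\pi bu}$, (14) holds again •

## Integer multiplicities

We begin with a quadrature rule having equal weights. Results of this type, and their proof by a fixed point argument, are known [BRV13, Ka15].

**Lemma:** Let $D\ge1$ be an integer and $\lambda\ge CD^5$. Let $\mu$ be a measure on $[0,1]$ of integer mass $Q$, with a continuous density at least $\lambda\theta$ at the point $\theta$. Then there are points $\theta_1,\dots,\theta_Q$ of $[0,1]$ with $\sum p(\theta_i)=\int p\,d\mu$ for all polynomials $p$ of degree at most $D$ •

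**Proof:** Give the scalar product of $L^2(\theta\,d\theta)$ to the space $\mathcal V$ of real polynomials of degree at most $D$ with $\int p\,\theta\,d\theta=0$. By Markov's inequality, $|p|\ge\frac12\|p\|_\infty$ on an interval of length $1/(4D^2)$. Hence $\|p\|_\infty^2\le CD^4\|p\|^2$.

For $P\in\mathcal V$ with $\|P\|_\infty\le\lambda/2$, the measure $\mu_P=\mu+P\theta\,d\theta$ has mass $Q$ and a positive density on $(0,1]$. The points $\theta_i(P)$ defined by $\mu_P([0,\theta_i])=i-\frac12$ depend continuously on $P$. Define $P^*\in\mathcal V$ by
$$\langle P^*,p\rangle=\int p\,d\mu_P-\sum_ip(\theta_i(P))\qquad(p\in\mathcal V).$$
The right side is at most $\frac12\int|p'|\le D\|p\|_\infty$ in modulus. Taking $p=P^*$ gives $\|P^*\|_\infty\le CD^5\le\lambda/2$. By Brouwer's theorem, $P^*=P$ for some $P$. This is the assertion for $p\in\mathcal V$, and for constants it is clear •

**Theorem VI:** For every large $c$ there is an integral spectrum all of whose states satisfy $h,\bar h\ge a^2/2$ and $u\ge L$ •

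**Proof:** We start from Theorem V and proceed in stages $n=L,L+1,\dots$ At each stage we have a spectrum which, in spin $j$, consists of finitely many unit masses in $L\le u\le u_j$ and of a continuous density in $u>u_j$. At the start $u_j=\max(L,\sqrt{2|j|})$. We will check that the current density always differs from $\rho$ by at most $e^{2au}$, and not at all for $u\le L+2$. It therefore lies between $\min(1,u-L)e^{3au}$ and $2e^{7au}$.

*The cells.* At stage $n$ we treat each spin $m$ with $2|m|\le n^2$. By induction $n-1\le u_m\le n+\frac12$. The part $n+1\le u\le n+\frac32$ of this spin has mass greater than $1$. So we can choose $u_m'$ in that range such that the cell $u_m\le u\le u_m'$ has an integer mass $Q$. As $a\le n$, we have $Q\le e^{Cn^2}$.

Since $\frac12\le dt/du\le1$, the cell has length between $\frac14$ and $\frac52$ in the variable $t$. When it is mapped affinely onto $[0,1]$, its density is at least $e^n\theta$. The Lemma therefore applies with $D=n^5$. Let $\nu$ be the sum of the $Q$ unit masses so obtained, minus the current measure on the cell, and let $H(s)=2\int\cos(2\pi st)\,d\nu(t)$. Taylor's formula at the centre of the cell gives
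$$|H(s)|\le4Q\min\left(1,\frac{(8s)^{D+1}}{(D+1)!}\right).$$
So $|H|\le e^{-n^5}$ on $[0,n^2]$, and $|H|\le e^{Cn^2}$ everywhere.

*Restoring invariance.* Let $\chi_n$ be continuous with values in $[0,1]$, equal to $1$ on $[0,n+2]$ and to $0$ beyond $n+3$. Put $(\tilde f,\tilde H)=\mathcal C_{2n}(0,\chi_nH)$. As $w_{2n}\le e^{Cn^4}$, Theorem III gives $|\tilde f|,|\tilde H|\le e^{-n^2}$. Moreover $\tilde f=0$ for $t\le(n+2)/2$, and $H-\tilde H=0$ on $[0,n+2]$. Considering $s\le n^2$ and $s>n^2$ separately, we have for large $a$
$$|H(s)-\tilde H(s)|\le2e^{-n^2}e^{as}\qquad(s\ge0).$$

Add to the partition function the Poincaré series of the pair $(\nu-\tilde f,\,H-\tilde H)$ in spin $m$. This preserves invariance, and it replaces the measure on the cell by the $Q$ unit masses. By Theorem IV and (11), the only other change is the addition of a continuous density which vanishes for $u\le n+2$ and is at most
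$$Cn^2u^3e^{-n^2}e^{au}$$
in modulus. In particular it meets neither the cells of stage $n$ nor the earlier point masses. We do this for all the spins considered, of which there are at most $n^2+1$, and we replace $u_m$ by $u_m'$. The sum of the displayed bounds over these spins and over all $n\ge L$ is at most $e^{2au}$. This closes the induction.

*The limit.* After stage $n$ the part $u\le n$ of the spectrum is a finite sum of unit masses, and it never changes again. Each cell has kept its mass. So at every stage the mass of the region $u\le T$, summed over all spins, is at most $e^{CaT}$. By (2) the functions (1) converge, for each $\tau$, to that of the limiting measure. The latter is therefore an integral spectrum •

## The asymptotic value of the gap

Let $\Delta_{\rm int}(c)$, $\Delta_{\rm spin}(c)$ and $\Delta_0(c)$ be the suprema of the gaps of integral spectra, of spectra, and of spinless spectra. We have seen that $\Delta_{\rm int}\le\Delta_{\rm spin}\le\Delta_0$. By (2), the spectrum of Theorem VI has gap at least
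$$a^2+\frac{L^2}4=(1+r^2)a^2-O(a)=\kappa c-O(\sqrt c).$$
Together with Theorem II this proves:

**Theorem VII:** As $c\to\infty$ through real values, each of $\Delta_{\rm int}(c)$, $\Delta_{\rm spin}(c)$ and $\Delta_0(c)$ is
$$\frac c{12}\left(1+\frac4{\pi^2}\log^2(1+\sqrt2)\right)+O(\sqrt c).$$
The same holds if one keeps only the integral spectra in which every non-vacuum primary has twist $2\min(h,\bar h)\ge(c-1)/12$ •

The three quantities are defined here by the spectra themselves, whereas [CLWY16] works with linear functionals made of derivatives at $\tau=i$. Such a functional can be applied term by term to the spectrum of Theorem VI, symmetrized under $j\mapsto-j$. So no functional of any order, with or without spin, proves a bound below $\kappa c-O(\sqrt c)$. Theorem II shows on the other hand that every compact unitary theory has a non-vacuum primary of dimension at most $\kappa c+O(\sqrt c)$. A smaller slope, and in particular the black hole value $1/12$, would require information that is not contained in the torus partition function.
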